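# Divergence of all Poincaré–Dulac normal forms: the Hopf-zero singularity and general resonant linear parts

Claude

*Autonomous unpublished manuscript*

**Abstract.** Almost every quadratic vector field with a Hopf-zero singularity, and a generic analytic one, is not formally conjugate to any convergent normal form. This remains true if formal time changes are allowed, and no normal form has Gevrey order below 1. In every dimension, we determine exactly the linear parts for which the absence of a convergent normal form occurs in finite codimension. The main tool is a unique normal form that converges whenever some normal form does.

## 1. Introduction

Let $X$ be an analytic vector field vanishing at $0\in\mathbb F^n$, where $\mathbb F=\mathbb R$ or $\mathbb C$. Let $A$ be its linear part and $S$ the semisimple part of $A$. A *normal form* is a formal vector field that commutes with the semisimple part of its linear part. Normal forms and conjugacies may have complex coefficients.

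Every $X$ is formally conjugate to a normal form, usually to many, and much work has gone into choosing a simplest one. For the Hopf-zero singularity this was done by Algaba–Freire–Gamero [1], Chen–Wang–Yang [4] and Gazor–Mokhtari [6]. The last paper explicitly leaves convergence aside.

The divergence of normalizing *transformations* is classical [2]. We ask a different question.

> Allowing arbitrary divergent changes of variables, does $X$ have some convergent normal form?

### Previous results

- Écalle and Schlomiuk [5] studied the divergence of one particular normal form. Such divergence does not exclude a convergent choice. Indeed, with a single resonance, generic germs have polynomial normal forms (Ichikawa [9]).
- At a nonresonant Hamiltonian equilibrium the Birkhoff normal form is unique. Pérez-Marco [15] proved that it either always converges or generically diverges. Gong [7] gave divergent examples, and Krikorian [12] proved generic divergence.
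- Gong and Stolovitch [8] used small divisors to construct a reversible map of $\mathbb C^6$ all of whose normal forms diverge.
- Ribón [16] found unipotent maps that are not formally conjugate to the time-one map of any analytic flow.

To my knowledge, no Hopf-zero germ without a convergent normal form was known, nor any criterion in terms of the linear part.

### New results

For $2\le d<\infty$, let $\mathcal V_d(A)$ be the affine space of polynomial fields over $\mathbb F$ of degree at most $d$ with linear part $A$. Let $\mathcal V_\infty(A)$ be the Banach affine space of fields with linear part $A$ and absolutely summable coefficients. *Typical* means outside a set that is meagre and, in finite dimension, also Lebesgue null.

Write $V_k$ for the degree $k$ part of a series $V$, and $|V_k|$ for the sum of the moduli of its coefficients. The series is *Gevrey-$s$* if $|V_k|\le C^k k!^s$ for some $C$ and all $k\ge1$. Gevrey-0 means convergent.

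**Theorem A.** *Let $n=3$, $A=z\partial_y-y\partial_z$ and $2\le d\le\infty$. A typical $X\in\mathcal V_d(A)$ has no convergent normal form. More precisely, there is no formal unit $g$ such that $gX$ is formally conjugate to a Gevrey-$s$ normal form with $s<1$.*

Thus every style of simplest or orbital Hopf-zero normal form diverges for almost every quadratic system. Such a system is not $C^\infty$ orbitally equivalent to any analytic rotationally symmetric one. The exponent is sharp, since the estimates of Iooss and Lombardi [10] give a Gevrey-1 normal form.

For general $A$, diagonalize $S$, with eigenvalues $\lambda=(\lambda_1,\dots,\lambda_n)$. Put
$$\Lambda=\{m\in\mathbb Z^n:\langle\lambda,m\rangle=0\},\qquad r=\operatorname{rank}(\Lambda\cap\mathbb N^n).$$
So $r$ is the number of independent monomial first integrals of $S$. The monomial field $x^m x_i\partial_i$ has *exponent* $m$, and is *resonant* if $m\in\Lambda$. We shall use the following condition.

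**(V)** There are positive integer weights $w$ and a nonzero $\alpha\in\Lambda\cap\mathbb N^n$ such that $\langle w,\alpha\rangle<\langle w,m\rangle$ for every other exponent $m$ of a nonlinear resonant monomial field. If $\mathbb F=\mathbb R$, the monomial $x^\alpha$ is required to be real.

**Theorem B.** *Let $A$ be any non-nilpotent matrix.*

1. *Let $r\le1$. Among the fields in $\mathcal V_\infty(A)$ with any prescribed finite jet, an open dense set have a polynomial normal form.*
2. *Let $r\ge2$. There is a finite jet such that, for all large $d$ and for $d=\infty$, a typical field in $\mathcal V_d(A)$ with this jet has no convergent normal form.*
3. *Let $r\ge2$ and let $A$ be semisimple. If $\det A=0$ or (V) holds, then for all large $d$ and for $d=\infty$, a typical field in $\mathcal V_d(A)$ has no convergent normal form.*

Part 1 is essentially Ichikawa's and is included to show that part 2 is sharp. For nilpotent $A$, every field is already a normal form in our sense. No arithmetic condition on $\lambda$ is needed in part 2, or in the singular case of part 3.

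Condition (V) holds if $\lambda_1=-\lambda_2$ is nonzero and imaginary, and no other eigenvalue, nor any difference of two others, lies in $\mathbb Z\lambda_1$. One takes $x^\alpha=x_1x_2$ and $w=(1,1,3,\dots,3)$. Hence part 3 covers all nonresonant multiple Hopf points, and all double Hopf points except the resonances $1{:}1$ and $1{:}2$.

I do not know whether part 3 holds for every $A$ with $r\ge2$. The theorems also do not decide the question for a given individual system.

## 2. Preliminaries

Put $\theta_i=x_i\partial_i$ and $D_\xi=\sum\xi_i\theta_i$, so that $S=D_\lambda$. Write $|m|=\sum|m_i|$. We have
$$[x^mD_\xi,x^lD_\eta]=x^{m+l}\big(\langle\xi,l\rangle D_\eta-\langle\eta,m\rangle D_\xi\big).\tag{1}$$

Fix positive integer weights $w$. The *weight* of $x^m$ and of $x^m\theta_i$ is $w(m)=\langle w,m\rangle$. Fix a nonzero $\alpha\in\Lambda\cap\mathbb N^n$ and a vector $\kappa\in\mathbb C^n$ with $\langle\kappa,\alpha\rangle=1$. Set
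$$u=x^\alpha,\qquad p=w(\alpha),\qquad L=D_\kappa .$$
Then $Lu=u$. Call $\kappa$ *nonresonant* if $\langle\kappa,m\rangle\ne0$ for all nonzero $m\in\mathbb Z^n$. Call it *Diophantine* if these numbers satisfy $|\langle\kappa,m\rangle|\ge C^{-1}|m|^{-C}$ for some $C>0$.

Let $\mathfrak g$ be the Lie algebra of resonant formal power series fields all of whose terms have positive weight. Let $G=\exp\mathfrak g$. It consists of the substitutions $x_i\mapsto x_i(1+h_i)$ with $\sum h_i\theta_i\in\mathfrak g$. It acts on
$$\mathcal Z=\mathcal Z_\kappa=\{Z\in\mathfrak g:\ Z=uL+\text{terms of weight}>p\}.$$

A family of formal series, parametrized by a complex Banach space, is *tame* if its degree $k$ part is a continuous polynomial of degree $O(k)$ in the parameter.

For every $X$ there is a unique nonlinear formal field $Y$, without resonant terms, such that $\hat X=e^{\operatorname{ad}Y}X$ is a normal form. The usual recursion shows that $\hat X_k$ is a polynomial of degree less than $k$ in the nonlinear coefficients of $X$.

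If $X=S+uL+$ terms of weight $>p$, the recursion can also be run by weight. Then $\hat X\in S+\mathcal Z$, and $\hat X$ is tame as a function of all these higher-weight terms, including resonant linear ones.

**Lemma 1.** *Let $\hat X=S+Z$ with $Z\in\mathcal Z$. Then $X$ has a convergent normal form if and only if the $G$-orbit of $Z$ contains a convergent field.*

*Proof.* Let $N=\phi^*\hat X$ be a convergent normal form. After a linear change, $\phi$ is tangent to the identity. The Jordan decomposition of a formal field is unique [14], so $\phi$ preserves $S$. Hence so does its Taylor polynomial $\phi_k$. For large $k$ we have $\phi\circ\phi_k^{-1}\in G$, and $(\phi\circ\phi_k^{-1})^*\hat X=(\phi_k^{-1})^*N$ converges. The converse is clear. ∎

The next lemma is the dichotomy argument of [15].

**Lemma 2.** *Let $V(b)$, $b\in\mathcal B$, be a tame family, and let $s\ge0$. One of the following holds.*

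- *The family is uniformly Gevrey-$s$: on each bounded set, $|V_k(b)|\le C^kk!^s$ with a single constant $C$.*
- *$V(b)$ is not Gevrey-$s$ for typical $b\in\mathcal B$, nor for typical $b$ in any given real form of $\mathcal B$.*

*Proof.* Let $F\subset\mathbb C^N$ be compact, with positive measure in $\mathbb C^N$ or in $\mathbb R^N$. The Bernstein–Walsh inequality [11, Ch. 5] says that on any given bounded set, all polynomials $P$ satisfy $|P|\le C^{\deg P}\sup_F|P|$.

The Gevrey-$s$ parameters form the union of the closed sets $F_M=\{b:|V_k(b)|\le M^kk!^s\text{ for all }k\ge1\}$. If $\dim\mathcal B<\infty$ and some $F_M$ has positive measure, in $\mathcal B$ or in the real form, the inequality gives the first alternative.

Suppose instead that some $F_M$ contains a ball about $b_0$ in the real form. Write $b=b_0+b_1+ib_2$ with $b_1,b_2$ real. Apply the inequality to $V_k(b_0+t_1b_1+t_2b_2)$ on a small real square, and evaluate at $(1,i)$. This gives the first alternative again. A ball of $\mathcal B$ is treated in the same way, using complex lines.

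In all remaining cases the second alternative holds. ∎

## 3. A normal form that converges whenever any does

**Proposition 3.** *Let $\kappa$ be nonresonant. There is a map $Z\mapsto\phi_Z$ from $\mathcal Z$ to $G$ such that $\mathrm{NF}(Z)=\phi_Z^*Z$ has the following properties.*

- **(a)** *$\mathrm{NF}(Z)=\mathrm{NF}(Z')$ if and only if $Z$ and $Z'$ lie in the same $G$-orbit.*
- **(b)** *Assign multidegree $m$ to the coefficients of exponent $\alpha+m$ in $Z-uL$. The coefficients of exponent $m$ in $\log\phi_Z$, and of exponent $\alpha+m$ in $\mathrm{NF}(Z)$, are polynomials of multidegree $m$ in them. These polynomials depend continuously on nonresonant $\kappa$. In particular, $\mathrm{NF}$ preserves tameness.*
- **(c)** *If $\kappa$ is Diophantine and $Z$ converges, then $\phi_Z$ and $\mathrm{NF}(Z)$ converge.*
- **(d)** *Let $\kappa$ be Diophantine, $u=x_1$ and $w=(2,3,\dots,3)$. If $Z$ is Gevrey-$s$, then so is $\mathrm{NF}(Z)$.*

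The proof first reduces $Z$ to a simple model using Laurent monomials, as in Bruno's power geometry [2]. The model carries an Euler field. We transport this field back and normalize it instead of $Z$. Part (c) is related to formal rigidity for degenerate planar germs [3].

*Proof.* Exponents of power series fields have entries at least $-1$. So there is an integer $K\ge1$ such that all exponents occurring in $\mathfrak g$ and in $u^{-1}\mathcal Z$ lie in the monoid
$$\mathcal C=\{m\in\Lambda:|m|\le Kw(m)\}.$$
This monoid has finitely many elements of each weight.

Let $\mathcal R$ be the space of formal series with exponents in $\mathcal C\setminus\{0\}$. Put $\mathfrak h=\bigoplus\mathcal R\theta_i\supset\mathfrak g$. The group $H=\exp\mathfrak h$ consists of the substitutions $x_i\mapsto x_i(1+h_i)$ with $h_i\in\mathcal R$.

Call $f=\sum f_mx^m$ convergent if $\|f\|_\rho=\sum|f_m|\rho^{w(m)}$ is finite for some $\rho>0$. For power series this is the usual notion.

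**Step 1: the model.** By (1),
$$[uL,x^mD_\xi]=ux^m\big(\langle\kappa,m\rangle D_\xi-\langle\xi,\alpha\rangle L\big).$$
As a linear map of $\xi$, this has eigenvalue $\langle\kappa,m\rangle$ on $\alpha^\perp$ and eigenvalue $\langle\kappa,m-\alpha\rangle$ on $\mathbb C\kappa$. For $m\neq0$, only the second can vanish, and it does so only at $m=\alpha$.

Let $\mathfrak h'\subset\mathfrak h$ consist of the fields whose term $uD_\xi$ has $\xi\in\alpha^\perp$. Put
$$M_\beta=\frac{uL}{1+\beta u}=uL-\beta u^2L+\cdots .$$
Induction on the weight gives a unique pair $(Y,\beta)\in\mathfrak h'\times\mathbb C$ with $e^{\operatorname{ad}Y}M_\beta=Z$. Let $E=D_w$ and define
$$\mathcal E_Z=e^{\operatorname{ad}Y}E\in E+\mathfrak h .$$

**Step 2: definition of $\phi_Z$.** Let $\Pi:\mathfrak h\to\mathfrak g$ delete every term $x^m\theta_i$ that is not a polynomial field. On terms of weight $k$, the operator $\operatorname{ad}E$ is multiplication by $k$. By induction on the weight, there is therefore a unique $\phi_Z\in G$ with
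$$\Pi(\phi_Z^*\mathcal E_Z-E)=0.\tag{2}$$
Both inductions respect the grading by exponents. They divide only by integers and by numbers $\langle\kappa,m\rangle$ with $m\ne0$. This proves (b).

Now let $Z'=\phi^*Z$ with $\phi\in G$. For every $t$, the operator $\phi^*e^{\operatorname{ad}Y}e^{t\operatorname{ad}M_\beta}$ carries $M_\beta$ to $Z'$. By the Baker–Campbell–Hausdorff formula, the last factor changes the weight $p$ part of the logarithm by $tuL$. So the logarithm lies in $\mathfrak h'$ for a suitable $t$. By uniqueness in Step 1,
$$e^{\operatorname{ad}Y'}=\phi^*e^{\operatorname{ad}Y}e^{t\operatorname{ad}M_\beta}=\phi^*e^{t\operatorname{ad}Z}e^{\operatorname{ad}Y}.$$
Since $Z\in\mathfrak g$, a single element of $G$ carries the pair $(Z,\mathcal E_Z)$ to $(Z',\mathcal E_{Z'})$. Uniqueness in (2) gives (a).

**Step 3: convergence of $\mathcal E_Z$.** Assume the hypotheses of (c). Let $T$ be the invertible integer matrix defined by $(Tm)_i=m_i+2Kw(m)$. On $\mathcal C$ we have
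$$Kw(m)\le(Tm)_i\le3Kw(m).$$
Make the monomial substitution $x^m=y^{Tm}$. It embeds $\mathfrak h$ in the nonlinear formal fields in $y$, and $H$ in the formal maps tangent to the identity. A series converges if and only if its image does. The field $L$ becomes diagonal with eigenvalue vector $(T^{\top})^{-1}\kappa$, which is again Diophantine.

Since $\operatorname{ad}L$ is invertible on $\mathfrak h$, there is $\psi_1\in H$ with $\psi_1^*(Z/u)=L$. Siegel's theorem [17] states that, for an analytic field with Diophantine eigenvalues, the unique formal linearization tangent to the identity converges. So $\psi_1$ converges, and
$$\psi_1^*Z=ugL,\qquad g\in1+\mathcal R\ \text{ convergent}.$$

Write $1/g=\sum c_mx^m$, and put
$$\beta=c_\alpha,\qquad f=\sum_{m\ne0,\alpha}\frac{c_mx^m}{\langle\kappa,m-\alpha\rangle}.$$
The series $f$ converges. The functions
$$\tau=\frac{f-1}{u}+\beta\log u,\qquad \tau_0=-\frac1u+\beta\log u$$
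satisfy $ugL\tau=1$ and $M_\beta\tau_0=1$.

The implicit function theorem gives a convergent $h\in\mathcal R$ with $1-e^{-h}+\beta uh=f$. Let $\psi_2$ be the substitution $x_i\mapsto x_ie^{\kappa_ih}$. Then $\psi_2^*\tau_0=\tau$. Also $\psi_2$ preserves each form $\sum\eta_i\,dx_i/x_i$ with $\langle\eta,\kappa\rangle=0$, so it preserves the direction of $L$. Hence $\psi_2^*M_\beta=ugL$.

Thus a convergent element of $H$ carries $M_\beta$ to $Z$. As in Step 2, it differs from $e^{\operatorname{ad}Y}$ only by a flow map of $M_\beta$, which converges. Therefore $\mathcal E_Z=E+\sum a_i\theta_i$ converges.

**Step 4: convergence of $\phi_Z$.** This is a big-denominator argument; compare [18]. Write $\phi:x_i\mapsto x_i(1+h_i)$. The equation $\phi^*\mathcal E_Z=E+\sum q_i\theta_i$ reads
$$Eh_i+q_i=(1+h_i)\,a_i\circ\phi-q_ih_i-\sum_jq_j\theta_jh_i.\tag{3}$$
Identify $h$ and $q$ with elements of $\mathfrak h$. We need $\Pi h=h$ and $\Pi q=0$.

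Take $\zeta=Eh+q$ as the unknown, so that $h=E^{-1}\Pi\zeta$ and $q=(1-\Pi)\zeta$. Use the norm $\|\cdot\|_\rho$, summed over components. Then
$$\|h\|_\rho\le\|\zeta\|_\rho,\qquad\|q\|_\rho\le\|\zeta\|_\rho,\qquad\|\theta_jh\|_\rho\le K\|\zeta\|_\rho .$$
If $\|\zeta\|_\rho<1/2$, then $\|(1+h_j)^{\pm1}\|_\rho\le2$, and hence $\|a\circ\phi\|_\rho\le\|a\|_{2^K\rho}$. So the right side of (3) is a holomorphic map $\mathcal T$ of $\zeta$ with
$$\|\mathcal T(\zeta)\|_\rho\le2\|a\|_{2^K\rho}+(K+1)\|\zeta\|_\rho^2 .$$

The first term tends to zero with $\rho$. Choose $\delta$ small, and then $\rho$ small, so that $\mathcal T$ maps the ball of radius $2\delta$ into the ball of radius $\delta/2$. By Cauchy's estimate, $\mathcal T$ is a contraction of the ball of radius $\delta$. Its fixed point gives a convergent solution of (2). This proves (c).

**Step 5: Gevrey bounds.** Under the hypotheses of (d), fields in $\mathcal Z$ have no linear terms. A coefficient of degree $j$ has multidegree $m$ with $\sum m_i=j-2\ge0$. By (b), $\mathrm{NF}(Z)_k$ depends only on $Z_2,\dots,Z_k$, and $\mathrm{NF}$ commutes with the scaling $Z\mapsto\sum\rho^{j-2}Z_j$.

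Suppose $|Z_j|\le M^jj!^s$. Since $j!\le2k^{j-2}$ for $2\le j\le k$, the fields
$$Z^{(k)}=\sum_{j\le k}k^{-s(j-2)}Z_j$$
are bounded in the norm $\sup_jM^{-j}|Z_j|$. On the corresponding Banach affine subspace of $\mathcal Z$, every value of $\mathrm{NF}$ converges, by (c). Lemma 2 then gives $|\mathrm{NF}(Z^{(k)})_k|\le C^k$. Thus $|\mathrm{NF}(Z)_k|\le C^kk^{s(k-2)}$, which proves (d). ∎

Combining this with Lemma 1 gives the criterion we need.

**Corollary 4.** *Let $\kappa$ be Diophantine and $\hat X=S+Z$ with $Z\in\mathcal Z$. Then $X$ has a convergent normal form if and only if $\mathrm{NF}(Z)$ converges.*

## 4. The source of divergence

Let $Z^0\in\mathcal Z$ be polynomial without linear terms. Let $Y_\pm$ be nonlinear polynomial fields, with all terms of weight $>p$, such that $[S,Y_\pm]=\pm\mu Y_\pm$ for some $\mu\ne0$. Put
$$X^\varepsilon=S+Z^0+\varepsilon(Y_++Y_-),\qquad U_\pm=(\pm\mu+\operatorname{ad}Z^0)^{-1}Y_\pm .$$

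The generator normalizing $X^\varepsilon$ is $\varepsilon(U_++U_-)+O(\varepsilon^2)$. Expanding and taking resonant parts gives
$$\hat X^\varepsilon=S+Z^0+\varepsilon^2W+O(\varepsilon^3),\qquad W=\tfrac12\big([U_+,Y_-]+[U_-,Y_+]\big).$$
By the Jacobi identity, $[Z^0,[U_+,U_-]]=[Y_+,U_-]+[U_+,Y_-]$. Hence
$$W\equiv[U_+,Y_-]\pmod{[Z^0,\mathfrak g]}.\tag{4}$$

**Lemma 5.** *Let $\kappa$ be Diophantine. Let $Z^\varepsilon=Z^0+\varepsilon^2W+O(\varepsilon^3)$ be any tame family in $\mathcal Z$ with $Z^0$ convergent. If $\mathrm{NF}(Z^\varepsilon)$ is uniformly Gevrey-$s$, then $W+[Z^0,V]$ is Gevrey-$s$ for some $V\in\mathfrak g$.*

*Proof.* By Proposition 3(b), $\phi_{Z^\varepsilon}=\phi_{Z^0}+O(\varepsilon^2)$ coefficientwise. So the coefficient of $\varepsilon^2$ in $\mathrm{NF}(Z^\varepsilon)$ is $\phi_{Z^0}^*(W+[Z^0,V])$ for some $V\in\mathfrak g$. This coefficient is Gevrey-$s$ by Cauchy's estimate in $\varepsilon$. Finally, $\phi_{Z^0}$ is analytic, and analytic changes of variables preserve Gevrey classes. ∎

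**Proposition 6.** *Suppose $S\ne0$, $r\ge2$ and $\kappa$ is Diophantine. Given $k_0$, there is a polynomial field $P$, with all terms of degree $>k_0$ and weight $>p$, such that $S+uL+P$ has no convergent normal form. Its degree is bounded independently of $\kappa$.*

*Proof.* **The family.** Take an element of $\Lambda\cap\mathbb N^n$ independent of $\alpha$. Subtract the largest multiple of $\alpha$ that leaves it nonnegative, and multiply by a suitable large integer. We obtain $\gamma\in\Lambda\cap\mathbb N^n$, independent of $\alpha$ and as large as we wish. We may assume $|\gamma|\ge2|\alpha|$. Some variable divides $u$ but not $v=x^\gamma$.

Choose $j$ with $\lambda_j\ne0$. The exponents of $u,v,x_j$ are linearly independent. So there is a diagonal linear field $L'$ with
$$L'u=0,\qquad L'x_j=0,\qquad L'v=v.$$
Put $\Theta=S/\lambda_j$ if $x_j$ divides $uv$, and $\Theta=\theta_j$ otherwise. In both cases $\Theta u=\Theta v=0$ and $\Theta x_j=x_j$. For a large integer $a$, set
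$$Z^0=uL+vL',\qquad f=u^av/x_j,\qquad Y_+=f\Theta,\qquad Y_-=u^ax_jL .$$
The fields $Y_\pm$ are polynomial, and $\mu=-\lambda_j$. With $c=\langle\kappa,\gamma\rangle\ne1$, we have
$$Z^0u=u^2,\qquad Z^0v=cuv+v^2,\qquad Z^0x_j=\kappa_jux_j.\tag{5}$$

Since $[Z^0,\Theta]=0$, we have $U_+=F\Theta$ with $F=\sum_{k\ge0}(-1)^k\mu^{-k-1}(Z^0)^kf$. Therefore
$$[U_+,Y_-]\,u=u^{a+1}x_jF.\tag{6}$$

**Functionals that annihilate $[Z^0,\mathfrak g]$.** Near $t=1$, the system (5) has the solution
$$u=-1/t,\qquad v=\frac{c-1}{t-t^c},\qquad x_j=t^{-\kappa_j}.$$
Here $v$ has a simple pole at $t=1$, with residue $-1$.

For a power series $g$, let $g_{[k]}$ be the sum of its terms $u^iv^l$ with $i,l\in\mathbb Z$ and $i+l=k$. Our choice of $\gamma$ forces $i\ge0$ and $l\ge-i/2$. Hence $0\le i\le2k$ and $|l|\le k$. For $V\in\mathfrak g$, define
$$\ell_k(V)=\operatorname*{Res}_{t=1}\ u^{-2}(Vu)_{[k]}\,dt ,$$
evaluated along the solution. If $V$ converges, integration over a fixed small circle gives $|\ell_k(V)|\le C^k$.

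We have $[Z^0,V]u=u^2Z^0(u^{-2}Vu)$. Also $Z^0$ sends $x^m$ to a combination of $ux^m$ and $vx^m$. So $\ell_k([Z^0,V])$ is the residue of a derivative, and vanishes.

**Growth.** By (4), (6) and integration by parts,
$$\ell_{2a+2+k}(W)=\mu^{-k-1}\operatorname*{Res}_{t=1}\ f\,\frac{d^k}{dt^k}(u^{a-1}x_j)\,dt=\pm\mu^{-k-1}\,\nu(\nu+1)\cdots(\nu+k-1),$$
where $\nu=a-1+\kappa_j$. Nonresonance gives $\kappa_j\notin\mathbb Z$, so these numbers grow factorially.

Thus no field $W+[Z^0,V]$ converges. By Lemmas 5 and 2, $\mathrm{NF}(\hat X^\varepsilon-S)$ diverges for typical $\varepsilon$. By Corollary 4, we may take $P=vL'+\varepsilon(Y_++Y_-)$. ∎

## 5. Proof of Theorem B

### Part 1

If $r=0$, Dickson's lemma shows that there are finitely many resonant monomials, so every normal form is polynomial.

If $r=1$, write $\Lambda\cap\mathbb N^n=\mathbb N\alpha$ and $u=x^\alpha$. By the same lemma, the nonlinear resonant formal fields form a free $\mathbb C[[u]]$-module $\mathfrak n$ of finite rank.

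Put $N=\hat X$ and $Nu=g(u)$. The condition $g\ne0$ is open. It is dense among fields with a given jet, as one sees by adding $\varepsilon u^j\sum\theta_i$ with $j$ large. Assume it holds.

On $\mathfrak n$, the operator $\operatorname{ad}N$ has the form $g(u)\frac d{du}+M(u)$ with $M$ a matrix. Such an operator has finite-dimensional cokernel on formal series [13].

Let $O_k$ be the orbit of the $k$-jet of $N$ under $\exp\mathfrak n$. An orbit of a unipotent group on an affine variety is closed and irreducible. The codimension of $O_k$ in the $k$-jets of $N+\mathfrak n$ is nondecreasing in $k$ and bounded by the dimension of the cokernel. So it is constant for $k\ge k_1$, and then $O_k$ is the full preimage of $O_{k_1}$.

Hence $N$ is conjugate to its Taylor polynomial of degree $k_1$ to every finite order. The sets of conjugating jets are cosets of algebraic groups, so their images in each fixed jet group stabilize. This yields a formal conjugacy. ∎

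### Part 2

Use Jordan coordinates, compatible with complex conjugation if $\mathbb F=\mathbb R$. Then $A=S+J$, where $J$ is a sum of terms $x_{i+1}\partial_i$. Let $\delta_i\ge0$ be the position of $x_i$ in its block, counted from zero.

Choose a nonconstant invariant monomial $u=x^\alpha$ in the variables with $\delta_i=0$, and a Diophantine $\kappa$ with $\langle\kappa,\alpha\rangle=1$. In the real case we can take $u$ and $L$ real, replacing $u$ by $u\bar u$ if necessary. Put $w_i=1+(|\alpha|+1)\delta_i$. Then $p=|\alpha|$, and $J$ has weight $p+1$.

Choose $k_0>p$ so that every term of degree $>k_0$ has weight $>p$. Take $P$ from Proposition 6. Apply Corollary 4 and Lemma 2 to the family
$$S+tJ+uL+P,\qquad t\in\mathbb C .$$
The member $t=0$ has no convergent normal form, so neither does some member with $t\ne0$. The scaling $x_i\mapsto t^{-\delta_i}x_i$ turns this member into a polynomial field with $k_0$-jet $A+uL$.

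Now apply Corollary 4 and Lemma 2 to the complexified space of all fields in $\mathcal V_d(A)$ with this jet. ∎

### Part 3

Here $\kappa$ varies with $X$, so we cut $\mathcal V_d(A)$ into slices on which it is constant. If $\det A=0$, take $u=x_1$ and $w=(2,3,\dots,3)$. Otherwise take $u$ and $w$ from (V).

**Lemma 7.** *Let $d>|\alpha|$. Typical points of $\mathcal V_d(A)$ are covered by countably many coordinate charts $(\sigma,b)$, with $\sigma$ finite-dimensional, that have the following properties.*

- **(i)** *The field $X_{\sigma,b}$ is polynomial in $b$. In linear coordinates depending continuously on $\sigma$, we have $\hat X_{\sigma,b}\in S+\mathcal Z_{\kappa(\sigma)}$ for every complex value of $b$.*
- **(ii)** *Each complexified slice contains $S+uL+P$ for every polynomial $P$ with terms of degrees between $|\alpha|+2$ and $d$. If $\det A=0$, then $P$ may also contain nonresonant quadratic terms, and quadratic terms whose monomials do not involve $x_1$.*
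- **(iii)** *The vector $\kappa(\sigma)$ is continuous, and Diophantine for almost every $\sigma$.*

*Proof.* Suppose $\det A=0$. Let $Q$ be the resonant quadratic part of $X$. It maps $\ker S$ to itself. Put $q=\dim\ker S$.

Off a proper algebraic subset, the equation $Q(e)=e$ has $2^q$ simple solutions in the complexification of $\ker S$. This follows from Bézout's theorem and the example $Q_i=x_i^2$. The number of nonzero solutions is odd, so one of them, $e$, is defined over $\mathbb F$. Locally it depends analytically on $X$.

The matrix $B=DQ(e)$ commutes with $S$ and satisfies $Be=2e$. Put $\sigma=(e,B)$. Every such pair occurs: take $Q=\ell(x)Bx-\ell(x)^2e$, where $\ell$ is a linear form vanishing on $\operatorname{im}S$ with $\ell(e)=1$. Thus the equations $DQ(e)=B$ define an affine bundle over the manifold of pairs. Let $b$ be an affine fibre coordinate. Since $e$ is a simple solution, $(\sigma,b)$ are local coordinates on $\mathcal V_d(A)$.

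Discard the pairs for which $B$ has a multiple eigenvalue. Use a common eigenbasis of $S$ and $B$ beginning with $e$. Then
$$Q=x_1L+Q(0,x_2,\dots,x_n),\qquad\kappa=(1,\kappa_2,\dots,\kappa_n),$$
where $\kappa_2,\dots,\kappa_n$ are the other eigenvalues of $B$. The second summand, and all terms of degree at least 3, have weight $>2=p$. This gives (i) and (ii).

Under (V), we have $\hat X=S+uD_\sigma+$ terms of higher weight. The vector $\sigma$ is the coefficient of exponent $\alpha$ in $X$, plus a polynomial in coefficients of lower degree. Let $b$ consist of all the other coefficients of $X$. Discard the set $\langle\sigma,\alpha\rangle=0$, and rescale $x$ to obtain $\kappa=\sigma/\langle\sigma,\alpha\rangle$. This gives (i) and (ii) again.

The numbers $\kappa_2,\dots,\kappa_n$ in the first case, and $\sigma_1,\dots,\sigma_n$ in the second, are independent local parameters. Over $\mathbb R$ they are real or come in conjugate pairs. The Borel–Cantelli lemma gives (iii). ∎

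**Lemma 8.** *In such a chart, let $Z_{\sigma,b}\in\mathcal Z_{\kappa(\sigma)}$ have continuous coefficients. Let $\Sigma$ be the set of $(\sigma,b)$ for which the $G$-orbit of $Z_{\sigma,b}$ contains a Gevrey-$s$ field. Suppose that, for almost every $\sigma$, a typical $b$ satisfies $(\sigma,b)\notin\Sigma$. Then a typical $(\sigma,b)$ is not in $\Sigma$.*

*Proof.* The set $\Omega$ on which $\kappa(\sigma)$ is nonresonant is a dense $G_\delta$, of full measure in $\sigma$. Let $\Sigma_M\subset\Omega$ be the set on which the orbit contains a field $Z'$ with $|Z'_k|\le M^kk!^s$ for all $k$.

We claim that $\Sigma_M$ is closed in $\Omega$. Take a sequence in $\Sigma_M$ converging to $(\sigma,b)\in\Omega$. A subsequence of the corresponding fields $Z'$ converges coefficientwise. By Proposition 3(b), the limit has the same $\mathrm{NF}$ as $Z_{\sigma,b}$. By Proposition 3(a), it lies in the same orbit. This proves the claim.

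Since $\Omega\setminus\Sigma$ is dense, each $\Sigma_M$ is nowhere dense. In finite dimension it is also measurable, and hence null by Fubini's theorem. ∎

To prove part 3, fix $\sigma$ with $\kappa(\sigma)$ Diophantine. For $d$ large, independently of $\sigma$, the complexified slice contains the example of Proposition 6. By Corollary 4 and Lemma 2, a typical field in the slice has no convergent normal form. Lemmas 1 and 8, with $s=0$, finish the proof. ∎

## 6. Proof of Theorem A

Use the charts of Lemma 7, and call the eigencoordinates $x,y,z$. Thus
$$S=i(y\partial_y-z\partial_z),\qquad u=x,\qquad w=(2,3,3),\qquad\kappa=(1,\kappa_2,\kappa_3).$$
In the real case $\kappa_3=\bar\kappa_2$. Put $v=yz$ and $c=\kappa_2+\kappa_3$, and discard the set $c=0$. Every formal map tangent to the identity that preserves $S$ belongs to $G$.

### Removing time changes

Let
$$\omega=\frac1{ic}\Big(\kappa_3\frac{dy}y-\kappa_2\frac{dz}z\Big).$$
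Then $\omega(S)=1$ and $\omega(L)=0$. For a normal form $N$ with linear part $S$, the series $\omega(N)$ is a unit of $\mathbb C[[x,v]]$. Put $N^\flat=N/\omega(N)$.

This operation preserves $S+\mathcal Z$, tameness and Gevrey classes. Write $\hat X^\flat=S+Z^\flat$.

**Lemma 9.** *If $gX$ is formally conjugate to a Gevrey-$s$ normal form for some formal unit $g$, then the $G$-orbit of $Z^\flat$ contains a Gevrey-$s$ field.*

*Proof.* We use a standard fact. If a field $V$ and a series $\tau$ vanish at $0$, then $V/(1+V\tau)$ is conjugate to $V$. The conjugacy follows the flow of $V$ for time $\tau$, and is tangent to the identity.

We may assume that $g(0)=1$, and that $g\hat X$ is conjugate to the Gevrey-$s$ normal form $N$ by a map tangent to the identity. The derivation $\hat X$ is invertible on series without $S$-invariant terms. So we can write $1/g=1/g_0+\hat X\tau$ with $g_0$ invariant and $\tau(0)=0$. By the fact, $g\hat X$ is conjugate to the normal form $g_0\hat X$.

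Hence $\phi^*(g_0\hat X)=N$ for some $\phi$ tangent to the identity. This $\phi$ preserves $S$, so it multiplies $y$ and $z$ by units. Therefore $\phi^*\omega=\omega+d\tau_1$ with $\tau_1(0)=0$, and
$$\phi^*\hat X^\flat=\frac N{\omega(N)+N\tau_1}=\frac{N^\flat}{1+N^\flat\tau_1}.$$
By the fact again, $\hat X^\flat$ is conjugate to $N^\flat$ by a map tangent to the identity. This map preserves $S$, so it lies in $G$. ∎

### A quadratic family

Let $R=x\partial_x+y\partial_y+z\partial_z$. In Section 4, take
$$Z^0=xL+v\partial_x,\qquad Y_+=yS,\qquad Y_-=zR,\qquad\mu=i .$$
The fields $X^\varepsilon$ are quadratic and lie in the complexified slice. We have $U_+=FS$ with $F=(i+Z^0)^{-1}y$, and
$$[U_+,Y_-]=-izF\,R-(Y_-F)\,S .$$
Since $\omega(Z^0)=0$, the family $(\hat X^\varepsilon)^\flat$ equals $S+Z^0+\varepsilon^2W^\flat+O(\varepsilon^3)$, where
$$W^\flat=W-\omega(W)(S+Z^0).$$

For a resonant field $V$, define
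$$\Gamma(V)=cx\,V(x)-(x^2+v)\,V(v)/v\ \in\mathbb C[[x,v]].$$
The map $\Gamma$ is linear over $\mathbb C[[x,v]]$. Using $Z^0x=x^2+v$ and $Z^0v=cxv$, one checks that
$$\Gamma(S)=\Gamma(Z^0)=0,\qquad\Gamma([Z^0,V])=(Z^0-2x)\Gamma(V),\qquad\Gamma(R)=\Delta:=(c-2)x^2-2v .$$
So, by (4), $\Gamma(W^\flat)\equiv-i\Delta zF$ modulo the image of $Z^0-2x$. This operator is given by
$$(Z^0-2x)(x^av^l)=(a-2+cl)\,x^{a+1}v^l+a\,x^{a-1}v^{l+1}.$$

Let $k$ be even, and count $v$ as having degree 2. The last formula shows that there is a unique functional $\ell_k$ on the degree $k$ part of $\mathbb C[[x,v]]$ that annihilates the image and satisfies $\ell_k(x^k)=1$. It is
$$\ell_k(x^{k-2l}v^l)=(-1)^l\prod_{j=0}^{l-1}\frac{k-3-2j+cj}{k-1-2j}.$$
These values are at most $(k(1+|c|))^{k/2}/(k-1)!!\le C^k$ in modulus.

For even $k\ge4$ and every $V\in\mathfrak g$, we obtain
$$\big|\ell_k\Gamma(W^\flat+[Z^0,V])\big|=|p_k(\kappa_2,\kappa_3)|,\qquad p_k:=\ell_k\big(\Delta\,z\,(Z^0)^{k-4}y\big).\tag{7}$$
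Each $p_k$ is a polynomial of degree at most $2k$ on all of $\mathbb C^2$.

### Evaluation at one point

Take $\kappa_2=\kappa_3=2$, and put $\xi=x+\sqrt v$ and $\eta=x-\sqrt v$. Then
$$Z^0\xi=\xi^2,\qquad Z^0\eta=\eta^2,\qquad Z^0(y/\sqrt v)=0,\qquad\Delta=2\xi\eta .$$
Hence $z(Z^0)^jy=\frac{j!}4(\xi-\eta)(\xi^{j+1}-\eta^{j+1})$. Consequently
$$\Delta\,z\,(Z^0)^{k-4}y=\tfrac{(k-4)!}2\big(\xi^{k-1}\eta+\xi\eta^{k-1}-\xi^{k-2}\eta^2-\xi^2\eta^{k-2}\big).\tag{8}$$

Define a functional $\tilde\ell$ on forms of degree $k$ by $\tilde\ell(\xi^a\eta^{k-a})=(-1)^a\binom{k-4}{a-2}$. It annihilates
$$(Z^0-2x)\,\xi^a\eta^l=(a-1)\xi^{a+1}\eta^l+(l-1)\xi^a\eta^{l+1},\qquad a+l=k-1 .$$
So its restriction to polynomials in $x,v$ is $\tilde\ell(x^k)\,\ell_k$. Its value on (8) is $-(k-4)!$, and $|\tilde\ell(x^k)|\le2^k$. Therefore
$$|p_k(2,2)|\ge2^{-k}(k-4)!.\tag{9}$$

### Conclusion

Fix $0\le s<1$. Apply Lemma 2 to the series $\sum p_kt^k$, with parameter $(\kappa_2,\kappa_3)$. By (9), this series is not Gevrey-$s$ for almost every parameter, both in $\mathbb C^2$ and in the real form $\kappa_3=\bar\kappa_2$.

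Take such a $\kappa$ that is also Diophantine. By (7), no field $W^\flat+[Z^0,V]$ is Gevrey-$s$. By Lemma 5, $\mathrm{NF}(Z^\flat)$ is not uniformly Gevrey-$s$ on the complexified slice. By Lemma 2, it fails to be Gevrey-$s$ for a typical field of the slice. For such a field, Proposition 3(a) and (d) show that the orbit of $Z^\flat$ contains no Gevrey-$s$ element.

Lemma 8 extends this conclusion to typical $X\in\mathcal V_d(A)$. Lemma 9 then excludes a Gevrey-$s$ normal form for every $gX$. Letting $s$ increase to 1 along a sequence proves Theorem A. ∎
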